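\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Near-linear universal graphs for all classes with small separators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every graph class with strongly sublinear separators has induced-universal graphs with $n(\log n)^{O(1)}$ vertices and edges. In particular, every such class has adjacency labels of $\log_2 n+O(\log\log n)$ bits. We also construct a graph with exactly $n$ vertices and $n(\log n)^{O(1)}$ edges that contains all $n$-vertex members of the class as spanning subgraphs. The separator method of Babai, Chung, Erd\H{o}s, Graham and Spencer from 1982 loses a power of $n$, while the recent near-linear bounds for planar and minor-free graphs depend on product structure. Our construction needs no structure theorem and no bound on the degrees.

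Furthermore, we obtain both kinds of universal graphs, of size $n^{1+o(1)}$, for every class of subexponential expansion. This hypothesis is sharp: for every $b>1$, both statements fail for a class of expansion $O(b^r)$.
\end{abstract}

\maketitle

\section{Introduction}

By the separator theorem of Lipton and Tarjan, every $n$-vertex planar graph can be split into balanced parts by deleting $O(\sqrt n)$ vertices. One of its early applications concerns universal graphs. A host graph is \emph{subgraph-universal} for a family of graphs if it contains every member as a subgraph, and \emph{induced-universal} if it contains every member as an induced subgraph. For $n$-vertex trees, the sparsest subgraph-universal hosts have $\Theta(n\log n)$ edges~\cite{CG}. For planar graphs, Babai et al.~\cite{BCEGS} used separators to obtain a host with $O(n^{3/2})$ edges. The same recursion gives $O(n^{1+\alpha})$ edges for every class with separators of size $O(n^\alpha)$, where $0<\alpha<1$; see~\cite{Chung}. Is this loss of a power of $n$ necessary, or do small separators already guarantee hosts of near-linear size? We show that they do, even for induced subgraphs.

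For graphs of bounded degree, separators have long been known to give much more. Bhatt et al.~\cite{BCLR} obtained $O(n\log n)$ edges for bounded-degree planar graphs, and Capalbo~\cite{Capalbo} obtained $O(n)$. Without a degree bound, progress came from the product structure of planar graphs. Dujmovi\'c et al.~\cite{DEGJMM} constructed induced-universal graphs for planar graphs with $n^{1+o(1)}$ vertices, and Esperet, Joret and Morin~\cite{EJM} achieved this bound for the edges as well. In 2026, Dujmovi\'c et al.~\cite{DGJMMW} extended both results to all proper minor-closed classes, using the graph minor structure theorem. Rotbart~\cite{Rotbart} reduced the number of vertices to $n(\log n)^{O(1)}$ for classes with product structure and to $n2^{O(\sqrt{\log n\log\log n})}$ for proper minor-closed classes.

Many classes with small separators are outside the scope of these results. For example, contact graphs of balls in $\mathbb R^3$ have separators of size $O(n^{2/3})$~\cite{MTTV}. They have unbounded degree and include the three-dimensional grids, so they neither exclude a minor nor have the product structure used in~\cite{DEGJMM}.

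\subsection{Our contribution}
A class $\calG$ has \emph{strongly sublinear separators} if there are constants $C$ and $\alpha<1$ with the following property: every $m$-vertex subgraph of a graph in $\calG$ has a set of at most $Cm^\alpha$ vertices whose deletion leaves components with at most $2m/3$ vertices each. Our main result covers all these classes.

\begin{theorem}\label{thm:main}
For every class $\calG$ with strongly sublinear separators there is a constant $c$ such that, for every $n\ge2$, some graph with $O(n\log^c n)$ vertices and edges contains all $n$-vertex graphs of $\calG$ as induced subgraphs.
\end{theorem}

Theorem~\ref{thm:main} applies to intersection graphs of balls of bounded ply in any fixed dimension~\cite{MTTV} and to string graphs without a fixed complete bipartite subgraph~\cite{Lee}. To our knowledge, even a bound of $n^{1+o(1)}$ on either the vertices or the edges was not known in the generality of the theorem. For minor-closed classes it also sharpens the bounds of~\cite{DGJMMW,Rotbart}. Some logarithmic factor in the number of edges is needed already for trees.

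If we only ask for subgraphs, then the host needs no additional vertices.

\begin{theorem}\label{thm:spanning}
For every class $\calG$ with strongly sublinear separators there is a constant $c$ such that, for every $n\ge2$, some graph with exactly $n$ vertices and $O(n\log^c n)$ edges contains all $n$-vertex graphs of $\calG$ as subgraphs.
\end{theorem}

We then determine how far these results extend in terms of shallow minors. A \emph{depth-$r$ minor} of $G$ is obtained from a subgraph of $G$ by contracting disjoint connected subgraphs of radius at most $r$. Let $\nabla_r(G)$ be the maximum of $|E(F)|/|V(F)|$ over all nonempty simple depth-$r$ minors $F$ of $G$. A class has \emph{expansion $f$} if $\nabla_r(G)\le f(r)$ for all its members $G$ and all $r\ge 0$. Classes with strongly sublinear separators have polynomial expansion~\cite{DN}. The threshold for hosts of size $n^{1+o(1)}$ lies at exponential expansion.

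\begin{theorem}\label{thm:threshold}
\leavevmode
\begin{enumerate}
\item[(a)] For every class of expansion $2^{o(r)}$, the $n$-vertex members have an induced-universal graph with $n^{1+o(1)}$ vertices and edges, and a subgraph-universal graph with $n$ vertices and $n^{1+o(1)}$ edges.
\item[(b)] For every $b>1$ there are $\delta>0$ and a class of expansion $O(b^r)$ such that, for infinitely many $n$, every induced-universal graph for its $n$-vertex members has at least $n^{1+\delta}$ vertices and every subgraph-universal graph has at least $n^{1+\delta}$ edges.
\end{enumerate}
\end{theorem}

We prove Theorems~\ref{thm:main}, \ref{thm:spanning} and~\ref{thm:threshold} in Sections~\ref{sec:main}, \ref{sec:spanning} and~\ref{sec:subexp}, respectively. The main idea is to replace one recursive partition of the graph by about $\log n$ partitions that need not be nested, each of which supplies one bit of the address of a vertex. Section~\ref{sec:distance} applies the construction to graph powers, and Section~\ref{sec:conclusion} lists open problems.

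\subsection{Further related work}
Induced-universal graphs with $2^k$ vertices correspond to adjacency labeling schemes with distinct labels of $k$ bits~\cite{KNR}. Theorem~\ref{thm:main} thus gives labels of $\log_2 n+O(\log\log n)$ bits, whereas the general scheme for $d$-degenerate graphs uses $(d+1)\lceil\log_2 n\rceil$ bits~\cite{KNR}. Smaller second-order terms are known for trees~\cite{ADK} and for graphs of bounded treewidth~\cite{RotbartTW}.

Bergold et al.~\cite{BILOSW} asked how small a host can be if it has to retain the structure of the class. They found outerplanar hosts of polynomial size for trees, and proved that planar hosts for planar graphs have exponential size. Bastide et al.~\cite{BEGHRW} extended this lower bound to hosts excluding any fixed minor. So the hosts in our theorems, although sparse, cannot in general exclude a fixed minor.

Several of our tools are borrowed. The use of shallow minors to find separators goes back to Plotkin, Rao and Smith~\cite{PRS}. Separators that are cheap apart from a few exceptional vertices were studied by Dvo\v r\'ak~\cite{Dvorak}, and Lemma~\ref{lem:partition} is a statement of this kind. Lemma~\ref{lem:balls} is a weighted and quantitative relative of uniform quasi-wideness~\cite{NOdM}. Deriving each coordinate from its own partition is a familiar device in metric embeddings; see for example~\cite{KL}. Giving shorter names to heavier vertices is standard in labeling schemes; see for example~\cite{DGJMMW}.

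\section{A universal graph for classes with small separators}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We use the hypothesis on separators only through the following result of Dvo\v r\'ak and Norin.

\begin{lemma}[\cite{DN}]\label{lem:DN}
Every class with strongly sublinear separators has expansion $f$ for some polynomial $f$.
\end{lemma}

Logarithms are binary. We assume throughout that $n$ is sufficiently large and put $L=\lceil\log n\rceil$. Unless stated otherwise, $G$ is a graph on $n$ vertices and $V=V(G)$. Weight functions are nonnegative, and $w(S)=\sum_{x\in S}w(x)$.

To see the idea, consider a graph of bounded degree. Suppose that we have $L$ partitions of its vertices into small clusters, and that every edge is cut by only a constant number of them. Choosing one bit for each cluster gives every vertex an address in $\{0,1\}^L$. Since the clusters are small, the bits can be chosen so that few vertices share an address. Adjacent vertices have almost the same address, so a vertex can name each of its neighbors with $O(\log L)$ further bits.

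In general there are two obstacles. A vertex of large degree cannot share a small cluster with most of its neighbors, and some edges may be cut many times. We deal with both by allowing a vertex to omit its lowest coordinates. The omitted bits leave room to record the cuts.

\subsection{Finding one partition}
We first delete a few vertices so that no set of small diameter is heavy.

\begin{lemma}\label{lem:balls}
Let $r,\nabla\ge1$ and $q\ge2$ be integers, and let $H$ be a graph with $\nabla_r(H)\le\nabla$ and a weight function $w$. There is a set $Z$ of at most $(\nabla rq)^{O(1)}$ vertices such that every set of vertices with pairwise distances at most $r$ in $H-Z$ has weight at most $w(V(H))/q$. The constant in the exponent is absolute.
\end{lemma}

\begin{proof}
We may assume that $w$ is a probability distribution. Let $u$ and $v$ be independent random vertices with this distribution, and put
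\[
m=8\nabla q^2,\qquad J=2q^2m^4(r+1).
\]
We define sets $\emptyset=Z_0\subseteq Z_1\subseteq\dots\subseteq Z_J$. Given $Z_{j-1}$, fix a breadth-first search tree from every vertex of $H-Z_{j-1}$. If $x$ and $y$ are vertices of this graph at distance at most $r$, let $R_j(x,y)$ be the path from $x$ to $y$ in the tree rooted at $x$. For all other pairs let $R_j(x,y)$ be empty. Obtain $Z_j$ from $Z_{j-1}$ by adding all vertices $z$ with $\Pr[z\in R_j(u,v)]>1/J$. There are at most $J(r+1)$ of them, so $|Z_J|\le J^2(r+1)=(\nabla rq)^{O(1)}$.

If $\Pr[R_j(u,v)\ne\emptyset]\le q^{-2}$ for some $j$, then $Z=Z_{j-1}$ is as required, since every set $S$ as in the statement satisfies $w(S)^2\le q^{-2}$. Suppose for a contradiction that there is no such $j$.

Choose $u_1,\dots,u_m,v_1,\dots,v_m$ according to $w$ and $j_1,\dots,j_m$ uniformly from $\{1,\dots,J\}$, all independently. Put $R_{ab}=R_{j_a}(u_a,v_b)$. Let $F$ be the bipartite graph with $m$ vertices on each side in which $ab$ is an edge if $R_{ab}\neq\emptyset$. By assumption,
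\begin{equation}\label{eq:many}
\mathbb E\,|E(F)|>m^2/q^2.
\end{equation}
A vertex $z$ satisfies $\Pr[z\in R_j(u,v)]>1/J$ for at most one $j$, because it is deleted afterwards. Hence $\Pr[z\in R_{ab}]\le2/J$. A \emph{conflict} is a pair of intersecting paths $R_{ab}$, $R_{a'b'}$ with $a\ne a'$ and $b\ne b'$. Two such paths are independent, so they intersect with probability at most $2(r+1)/J$. Thus a conflict exists with probability at most $m^4(r+1)/J=1/(2q^2)$.

Consider an outcome without conflicts. Let $A_a$ be the set of vertices that lie on at least two of the paths $R_{a1},\dots,R_{am}$, and let $B_b=\bigcup_a(V(R_{ab})\setminus A_a)$. A vertex of $A_a$ lies on no path $R_{a'b'}$ with $a'\ne a$, as this would give a conflict. So the sets $A_a$ are disjoint from each other and from all sets $B_b$. The sets $B_b$ are pairwise disjoint too. Indeed, a common vertex of $R_{ab}$ and $R_{a'b'}$ with $b\ne b'$ forces $a=a'$ and therefore belongs to $A_a$.

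Let $F'$ be the subgraph of $F$ induced by its vertices of degree at least two. For $a\in V(F')$, the set $A_a$ contains $u_a$ and is closed under taking ancestors in the search tree. It therefore induces a subgraph of radius at most $r$, and it meets each nonempty $R_{ab}$ in a nonempty initial segment. For all other $a$ the set $A_a$ is empty. For $b\in V(F')$, the vertex $v_b$ lies on paths with two different first indices, so it belongs to no $A_a$. Hence $B_b$ is a union of paths of length at most $r$ that end in $v_b$. For every edge $ab$ of $F'$, the path $R_{ab}$ contains an edge between $A_a$ and $B_b$. Thus $F'$ is a depth-$r$ minor of $H$, and $|E(F)|\le2m\nabla+2m\le4m\nabla$.

It follows that $\mathbb E\,|E(F)|\le4m\nabla+m^2/(2q^2)=m^2/q^2$, contradicting~\eqref{eq:many}.
\end{proof}

The next lemma is the usual ball-growing argument, which goes back to Awerbuch~\cite{Awerbuch}.

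\begin{lemma}\label{lem:growing}
Let $H$ be a graph on at most $n$ vertices with a weight function $c$, and let $p\ge1$. There is a set $X$ with $c(X)\le c(V(H))/p$ such that every component of $H-X$ has diameter at most $8pL$.
\end{lemma}

\begin{proof}
If $c$ is zero, take $X=V(H)$. Otherwise scale $c$ to have total weight $1$ and put $c'=c+1/n$. Grow a ball around any vertex until, for the first time, the next layer has at most $1/(2p)$ times the $c'$-weight of the ball. Add this layer to $X$, remove the ball and the layer, and repeat in the remaining graph. The weight of a ball starts at $1/n$ or more and never exceeds $2$. So its radius is at most $\log(2n)/\log(1+1/(2p))\le4pL$. The balls are the components of $H-X$, and $c(X)\le c'(V(H))/(2p)\le1/p$.
\end{proof}

Fix integers $d,\rho\ge1$ and put $s=(d+1)^\rho$. From now on $G$ comes with a \emph{pointer system}, that is, a digraph on $V$ of out-degree at most $d$ in which every arc joins two vertices that are adjacent in $G$. Let $D(u)$ be the set of vertices that can be reached from $u$ by a directed path of length at most $\rho$. Then $u\in D(u)$ and $|D(u)|\le s$. We want partitions that split few of these sets.

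\begin{lemma}\label{lem:partition}
Let $k,t,\nabla\ge1$ and $q\ge2$ be integers, let $r=8sktL$, and assume $\nabla_r(G)\le\nabla$. There is a number $Q=(\nabla rq)^{O(1)}$, depending only on $\nabla,r,q$ and with an absolute constant in the exponent, such that the following holds. For all weight functions $w,\mu$ and every $T>0$ with $w(V)\le q^kT$, there are a set $Z\subseteq V$ and a partition of $V\setminus Z$ such that
\begin{enumerate}
\item[(i)] $|Z|\le Q\,w(V)/T$;
\item[(ii)] every part has $w$-weight at most $T$;
\item[(iii)] the vertices $u$ for which $D(u)$ meets two or more parts have total $\mu$-weight at most $\mu(V)/t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c(x)=\sum_{u:\,x\in D(u)}\mu(u)$, so that $c(V)\le s\mu(V)$. We delete vertices in $k$ rounds. In each round we treat every component $H$ of the current graph whose $w$-weight exceeds $T$. We first delete the set given by Lemma~\ref{lem:balls}. From what remains of $H$ we then delete the set given by Lemma~\ref{lem:growing} for $c$ and $p=skt$. The new components have diameter at most $r$, and hence $w$-weight at most $w(V(H))/q$. After $k$ rounds all components have $w$-weight at most $T$.

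Let $Y$ and $X$ be the sets of all vertices deleted by Lemma~\ref{lem:balls} and by Lemma~\ref{lem:growing}, respectively. Each round treats at most $w(V)/T$ components, so
\[
|Y|\le k(\nabla rq)^{O(1)}w(V)/T\qquad\text{and}\qquad c(X)\le k\,c(V)/p\le\mu(V)/t.
\]
Let $Z$ consist of $\bigcup_{y\in Y}D(y)$ and all vertices of $w$-weight more than $T$. Since $sk\le r$, this gives~(i). As parts take the components of $G-X-Y$ and the single vertices of $X$, with $Z$ removed. This gives~(ii).

Suppose that $D(u)\cap X=\emptyset$, and let $x\in D(u)\setminus Z$. A directed path of length at most $\rho$ from $u$ to $x$ lies in $D(u)$ and so avoids $X$. It also avoids $Y$, since otherwise $x\in Z$. Thus $x$ lies in the component of $G-X-Y$ that contains $u$, and $D(u)$ meets at most one part. The vertices $u$ with $D(u)\cap X\ne\emptyset$ have total $\mu$-weight at most $c(X)$, which proves~(iii).
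\end{proof}

\subsection{Combining the partitions}
A \emph{cluster system of width $P\ge1$} consists of a nonnegative integer \emph{height} $h(x)$ for every vertex $x$ and, for every \emph{coordinate} $i\in\{1,\dots,L\}$, a partition $\calK_i$ of $\{x:h(x)<i\}$ into \emph{clusters}, such that
\begin{equation}\label{eq:system}
\sum_{x\in V}2^{h(x)}\le3sn\qquad\text{and}\qquad\sum_{x\in K}2^{h(x)}\le P2^i\quad\text{for all }i\text{ and all }K\in\calK_i.
\end{equation}
In particular, all heights are less than $2L$. A vertex $u$ is \emph{cut at $i$} if $D(u)$ meets two or more clusters of $\calK_i$. Let $\cut(u)$ be the number of coordinates at which $u$ is cut.

Recording one cut will take $s+\lceil\log L\rceil$ bits, so we put $\lambda=2^{s+\lceil\log L\rceil}$. The following lemma is the heart of the proof. It says that the heights can pay for all cuts.

\begin{lemma}\label{lem:system}
Let $\calG$ have polynomial expansion. There is $P=L^{O(1)}$ such that every $n$-vertex graph in $\calG$, with any pointer system, has a cluster system of width $P$ in which
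\begin{equation}\label{eq:pay}
2^{h(x)}\ge\lambda^{\cut(u)}\qquad\text{for all }u\in V\text{ and }x\in D(u).
\end{equation}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:partition} with $q=2$, $k=\lceil\log(2sn)\rceil$ and $t=8sL\lambda$. Then $r=L^{O(1)}$, so we may take $\nabla=L^{O(1)}$ and $Q=L^{O(1)}$, independently of $G$. Put $P=16sLQ$.

We run a process in which every vertex $u$ has a \emph{mass} $\mu(u)$, which starts at $1$ and never decreases. At all times we let
\[
w(x)=\sum_{u:\,x\in D(u)}\mu(u).
\]
A vertex $x$ is \emph{active at $i$} if $w(x)<2^i$. For each coordinate $i$ we maintain a partition $\calK_i$ of the vertices that are active at $i$. Initially they form a single cluster, and a vertex leaves its cluster when it ceases to be active.

As long as some $K\in\calK_i$ has $w(K)>P2^i$, we perform the following step. Apply Lemma~\ref{lem:partition} with $T=P2^{i-1}$, with $w$ set to zero outside $K$, and with $\mu(u)$ set to zero unless $D(u)$ meets $K$. The total of these restricted masses is at most $w(K)$. The lemma applies as long as $w(V)\le2sn$, which we verify below. Then:
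\begin{enumerate}
\item Replace $K$ by its nonempty intersections with the parts.
\item Multiply $\mu(u)$ by $\lambda$ whenever $D(u)$ meets two or more of these new clusters.
\item Add $2^i$ to $\mu(z)$ for every $z\in Z\cap K$, so that $z$ is no longer active at $i$.
\end{enumerate}
The step increases $w(V)$ by at most
\begin{equation}\label{eq:increase}
s\left(\frac{\lambda\,w(K)}{t}+2^i\,\frac{Q\,w(K)}{P2^{i-1}}\right)=\frac{w(K)}{4L}.
\end{equation}

The added weight may overload other clusters, at any coordinate. To control this, consider the total excess
\[
\Phi=\sum_{j=1}^{L}\ \sum_{K'\in\calK_j}\max\{0,\;w(K')-P2^{j-1}\}.
\]
Replacing $K$ decreases $\Phi$ by $w(K)-P2^{i-1}\ge w(K)/2$, because the new clusters have no excess. Every vertex lies in at most $L$ clusters, so by~\eqref{eq:increase} the new masses increase $\Phi$ by at most $w(K)/4$. Removing inactive vertices does not increase $\Phi$. Altogether, the step decreases $\Phi$ by at least $w(K)/4\ge1$, and it does not increase $\Phi+L\,w(V)$. The latter quantity is initially at most $2Lsn$. Hence $w(V)\le2sn$ throughout, and the process terminates.

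At the end put $h(x)=\lfloor\log w(x)\rfloor$. Then $x$ is active at $i$ exactly if $h(x)<i$, and~\eqref{eq:system} holds. If $u$ is cut at $i$, then two vertices of $D(u)$ were placed in different new clusters in some step at coordinate $i$, and this step multiplied $\mu(u)$ by $\lambda$. So $w(x)\ge\mu(u)\ge\lambda^{\cut(u)}$ for all $x\in D(u)$. Since $\lambda$ is a power of two, \eqref{eq:pay} follows.
\end{proof}

\subsection{Constructing the host}
We choose the bits of the clusters with the Beck--Fiala theorem.

\begin{lemma}[\cite{BF}]\label{lem:BF}
If every column of a real matrix has $\ell_1$-norm at most $P$, then the columns can be multiplied by signs so that every row sum has absolute value at most $2P$.
\end{lemma}

Consider any cluster system of width $P\le\sqrt n$. We only use the coordinates up to $\ell$, where $\ell$ is the largest integer with
\[
2^\ell\le\frac{n}{100PL^2}.
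\]
This choice will be convenient in Section~\ref{sec:spanning}. Once every cluster has a bit, the \emph{address} of a vertex $x$ is the string of the bits of its clusters at the coordinates $i$ with $h(x)<i\le\ell$. It is empty if $h(x)\ge\ell$. Let $n_h$ be the number of vertices of height $h$.

\begin{lemma}\label{lem:bits}
The bits can be chosen so that the following holds for all $0\le h\le i\le\ell$ and every binary string $\sigma$ indexed by $i+1,\dots,\ell$. The number of vertices of height $h$ whose address agrees with $\sigma$ differs from $n_h2^{i-\ell}$ by at most $2P(\ell-i)2^{i-h}$.
\end{lemma}

\begin{proof}
Let $S(h,\sigma)$ be the set of these vertices. We choose the bits from coordinate $\ell$ downwards. For $i=\ell$ there is nothing to prove. Suppose that the bits above coordinate $i\ge1$ are chosen and that the claim holds for $i$.

Form a matrix with a column for every $K\in\calK_i$, a row for every pair $(h,\sigma)$ with $h<i$, and entries $2^{h-i}|K\cap S(h,\sigma)|$. By~\eqref{eq:system} every column sum is at most $P$. Use the signs from Lemma~\ref{lem:BF} as the bits at coordinate $i$. They split $S(h,\sigma)$ into two sets whose sizes differ from $|S(h,\sigma)|/2$ by at most $P2^{i-h}$. These sizes therefore differ from $n_h2^{i-1-\ell}$ by at most
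\[
P(\ell-i)2^{i-h}+P2^{i-h}=2P(\ell-i+1)2^{i-1-h}.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:bits} with $i=h$ and by~\eqref{eq:system}, at most
\[
I=\lceil3sn2^{-\ell}+2PL\rceil=O(PL^2)
\]
vertices share both their height and their address. For heights above $\ell$ this follows from~\eqref{eq:system} alone. We distinguish such vertices by an \emph{index} in $\{1,\dots,I\}$. The \emph{key} of a vertex consists of its height, its address and its index, so distinct vertices of $G$ have distinct keys. The \emph{view} of $u$ is the list of the keys of the vertices in $D(u)$, in any order.

\begin{lemma}\label{lem:views}
Fix $n$, $P$ and integers $g,c\ge0$. Over all graphs and cluster systems of width $P$, the vertices $u$ with $\min_{x\in D(u)}h(x)=g$ and $\cut(u)=c$ have at most
\[
(PL)^{O(s)}\binom Lc2^{sc}\max\{1,2^{\ell-g}\}
\]
different views.
\end{lemma}

\begin{proof}
There are $(PL)^{O(s)}$ choices for the length of the list and for the heights and indices in it. There are $\binom Lc$ choices for the coordinates at which $u$ is cut, and at most $2^{sc}$ choices for the address bits at these coordinates. At any other coordinate $i$ with $g<i\le\ell$, all vertices of $D(u)$ that have a bit lie in one cluster, so a single bit describes them all. No vertex of $D(u)$ has a bit at a coordinate $i\le g$.
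\end{proof}

\begin{proposition}\label{prop:induced}
Consider a family of $n$-vertex graphs, each with an orientation of out-degree at most $d$ as its pointer system, and let $\rho=2$. Suppose that each has a cluster system of width $P\le\sqrt n$, with keys as above, and that at most $N$ different views occur in the family. Then the family has an induced-universal graph with $O(N)$ vertices and edges.
\end{proposition}

\begin{proof}
The \emph{label} of a vertex consists of its key and the set of keys of its out-neighbors. The vertices of the host are all labels that occur in the family. Two labels are adjacent if they occur at the ends of an edge in some graph of the family.

Let $G$ be in the family. Its vertices have distinct labels, and its edges are mapped to edges of the host. Conversely, if the labels of $u,v\in V(G)$ are adjacent in the host, then one of them lists the key of the other as that of an out-neighbor. Since keys are distinct in $G$, this implies $uv\in E(G)$. So $G$ is an induced subgraph of the host.

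The set $D(u)$ contains $u$, its out-neighbors and their out-neighbors. Hence the label of $u$, and the pair of labels on any arc leaving $u$, are assembled from the at most $s$ keys in the view of $u$. Every view therefore accounts for $O(1)$ vertices and edges of the host.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:DN}, the class has polynomial expansion. As $\nabla_0$ is bounded, its members are $d$-degenerate for some constant $d$ and have orientations of out-degree at most $d$. Take $\rho=2$ and the cluster systems of width $P=L^{O(1)}$ from Lemma~\ref{lem:system}. By~\eqref{eq:pay} and~\eqref{eq:system}, every pair $(g,c)$ that occurs satisfies $\binom Lc2^{sc}\le\lambda^c\le2^g\le3sn$, and so
\[
\binom Lc2^{sc}\max\{1,2^{\ell-g}\}\le\max\{2^g,2^\ell\}\le3sn.
\]
There are $O(L^2)$ such pairs. By Lemma~\ref{lem:views}, the number of views is therefore
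\begin{equation}\label{eq:views}
N\le nL^{O(1)}.
\end{equation}
Proposition~\ref{prop:induced} completes the proof.
\end{proof}

\section{Embedding into a host on exactly $n$ vertices}\label{sec:spanning}

So far we have only used the upper bound in Lemma~\ref{lem:bits}. The lower bound shows that the addresses are spread almost uniformly, and a matching then removes the remaining imbalance. Matchings were used in~\cite{EJM} to compress a host for planar graphs to $(1+o(1))n$ vertices.

\begin{proposition}\label{prop:spanning}
Under the assumptions of Proposition~\ref{prop:induced}, the family has a subgraph-universal graph with exactly $n$ vertices and at most $N(PL)^{O(1)}$ edges.
\end{proposition}

\begin{proof}
Put $i=\lceil2\log L\rceil$, $M=2^{\ell-i}$ and $a=n/M$. Then $100PL^22^i\le a=O(PL^4)$. Divide the $n$ vertices of the host into $M$ \emph{cells} of size $\lfloor a\rfloor$ or $\lceil a\rceil$, one for each binary string indexed by $i+1,\dots,\ell$. Two cells are \emph{neighbors} if their strings differ in one position.

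Call a key, and a vertex with this key, \emph{heavy} if its height exceeds $i$, and \emph{light} otherwise. Since $I2^\ell=O(n)$, the number of possible heavy keys is at most $I2^{\ell-i}+2LI=O(n/L^2)$. We reserve a different host vertex for each of them, using $O(a/L^2)$ vertices from every cell. This vertex is the only \emph{allowed position} of the key. A light key \emph{belongs} to the cell whose string agrees with its address. Its allowed positions are all vertices of this cell and of its neighbors.

Whenever two keys occur at the ends of an edge in some graph of the family, we join all allowed positions of the first to all allowed positions of the second, omitting loops. There are $O(N)$ such pairs of keys, so the host has $O(NL^2a^2)$ edges, as claimed.

It remains to map the vertices of a graph $G$ in the family to distinct allowed positions. Put the heavy vertices in their reserved positions, and call all unoccupied host vertices \emph{free}. There are equally many free vertices and light vertices, namely $n-O(n/L^2)$. Summing Lemma~\ref{lem:bits} over $h\le i$ shows that the number of light vertices belonging to a cell differs from its average by at most $4PL2^i\le a/(25L)$. Hence, with $\varepsilon=1/(20L)$, both the number of light vertices and the number of free vertices of each cell lie between $(1-\varepsilon)a$ and $(1+\varepsilon)a$.

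For a set $A$ of cells, let $A^+$ consist of $A$ and its neighbors. By Hall's theorem it suffices to show that $A^+$ has at least as many free vertices as $A$ has light vertices. Recall that in a hypercube at least $|A|$ edges leave any set $A$ of at most half the vertices. So if $|A|\le M/2$, then $|A^+|\ge(1+1/L)|A|$, and the claim follows from $(1-\varepsilon)(1+1/L)\ge1+\varepsilon$.

If $|A|>M/2$, let $B$ be the set of cells outside $A^+$. Then $|B|\le M/2$, and by the same estimate $B^+$ has at least as many light vertices as $B$ has free vertices. Since $B^+$ is disjoint from $A$ and the two totals are equal, the claim follows by taking complements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spanning}]
Apply Proposition~\ref{prop:spanning} with $P=L^{O(1)}$ and the bound~\eqref{eq:views}.
\end{proof}

\section{Universal graphs for classes of subexponential expansion}\label{sec:subexp}

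Lemma~\ref{lem:system} uses minors whose depth is a power of $\log n$. For subexponential expansion we can only afford depth $O(\log n)$. On the other hand, we now have room to record a small constant fraction of the coordinates as cuts. So we choose each partition only once, and spread the cuts by iterative reweighting in the manner of Welzl~\cite{Welzl}.

\begin{lemma}\label{lem:subexp}
Let $\calG$ have expansion $2^{o(r)}$, and fix an integer $t\ge2$. For all sufficiently large $n$ there is $P\le n^{C/t}$, where $C$ is an absolute constant, such that every $n$-vertex graph in $\calG$, with any pointer system, has a cluster system of width $P$ in which $\cut(u)\le2L/\log t$ for all $u$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:partition} with $k=t$ and $q=\lceil(3n)^{1/t}\rceil$. Here $r=8st^2L=O(\log n)$, so we may take $\nabla=n^{o(1)}$. Hence $P=LQ$ is at most $n^{C/t}$ for large $n$.

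Start with $h(x)=0$ and $\mu(x)=1$ for all $x$. For $i=1,\dots,L$ in this order, apply Lemma~\ref{lem:partition} with $w(x)=2^{h(x)}$ and $T=P2^i$. Then set $h(z)=i$ for all $z\in Z$, and multiply $\mu(u)$ by $t$ whenever $D(u)$ meets two or more parts. This step increases $w(V)$ by at most $2^i|Z|\le w(V)/L$. So $w(V)\le(1+1/L)^Ln\le3n\le q^kT$ throughout, and the lemma is applicable in every step.

Let $\calK_i$ be the partition from step $i$, restricted to the vertices whose final height is less than $i$. These vertices already had their final height before step $i$, so~\eqref{eq:system} holds. Every step at most doubles $\mu(V)$. At the end we therefore have $t^{\cut(u)}\le\mu(u)\le n2^L\le4^L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
(a) As before, the graphs in the class have orientations of bounded out-degree, and we take $\rho=2$. Fix a large integer $t$ and put $\gamma=2/\log t$. We may assume $\gamma<1/2$ and $C/t<1/2$. By Lemmas~\ref{lem:subexp} and~\ref{lem:views}, the number of views is
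\[
N\le(PL)^{O(s)}\,n\sum_{c\le\gamma L}\binom Lc2^{sc}\le(PL)^{O(s)}\,n\,2^{(H(\gamma)+s\gamma)L},
\]
where $H$ is the binary entropy function. So the hosts in Propositions~\ref{prop:induced} and~\ref{prop:spanning} have size at most $n^{1+H(\gamma)+s\gamma+O(s/t)}$ for all sufficiently large $n$. The exponent tends to $1$ as $t\to\infty$.

(b) We use a counting argument as in~\cite{BCEGS}. Choose a positive integer $p$ with $2^{1/p}\le b$. Consider the graphs obtained from cubic graphs by replacing every edge by a path of length $p$, together with their subgraphs. A connected subgraph of radius at most $r$ contains $O(2^{r/p})$ vertices that have degree three in the whole graph. The number of edges leaving it exceeds the number of these vertices by at most two. Hence the class has expansion $O(b^r)$.

For even $m$ there are $m^{3m/2}2^{-O(m)}$ or more labeled cubic graphs on $m$ vertices~\cite{Bollobas}, and hence at least $m^{m/2}2^{-O(m)}$ non-isomorphic ones. Their subdivisions are non-isomorphic and have $n=(3p-1)m/2$ vertices and $3pm/2$ edges. A host with $N$ vertices has at most $\binom Nn\le(eN/n)^n$ induced subgraphs on $n$ vertices. If it is induced-universal, then $N=\Omega(n^{1+1/(3p-1)})$. Likewise, a host with $E$ edges has at most $\binom{E}{3pm/2}$ subgraphs with $3pm/2$ edges and no isolated vertices. If it is subgraph-universal, then $E=\Omega(n^{1+1/(3p)})$. Thus $\delta=1/(4p)$ is as required.
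\end{proof}

\section{Universal graphs for graph powers}\label{sec:distance}

Section~\ref{sec:main} allows any pointer system and any constant $\rho$. This gives more than adjacency, and it reaches some dense classes. Recall that the \emph{$k$-th power} of a graph joins all pairs of distinct vertices at distance at most $k$.

\begin{theorem}\label{thm:distance}
Let $\calG$ have strongly sublinear separators and fix $k\ge1$. The $n$-vertex graphs of $\calG$ admit labels of $\log n+O(\log\log n)$ bits such that the labels of any two vertices $u,v$ determine $\min\{\dist(u,v),k+1\}$. In particular, the $k$-th powers of these graphs have an induced-universal graph with $n(\log n)^{O(1)}$ vertices.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:DN} the class has bounded expansion. By the theorem of Ne\v set\v ril and Ossona de Mendez on low tree-depth colorings~\cite{NOdM}, its members can therefore be colored with a bounded number of colors so that any $k+1$ or fewer colors induce a subgraph of tree-depth at most $k+1$. Such a subgraph has no path on $2^{k+1}$ vertices. In each of these subgraphs take a depth-first search forest, and let every vertex point to its parent in each forest. This is a pointer system of bounded out-degree. Put $\rho=2^{k+1}$, so that $D(u)$ contains all ancestors of $u$ in all the forests.

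Label $u$ by its view together with the distances $\dist(u,z)\le\rho$ for $z\in D(u)$. The proof of~\eqref{eq:views} holds for every pointer system and every fixed $\rho$, so only $nL^{O(1)}$ labels occur, and we can number them with $\log n+O(\log\log n)$ bits.

By comparing keys, the labels of $u$ and $v$ determine the minimum of $\dist(u,z)+\dist(z,v)$ over $z\in D(u)\cap D(v)$, taken to be infinite if there is no such $z$. This minimum is at least $\dist(u,v)$. If $\dist(u,v)\le k$, then a shortest path from $u$ to $v$ lies in one of the chosen subgraphs. Every edge of that subgraph joins a vertex to one of its ancestors, so some vertex of the path is an ancestor of both $u$ and $v$. In this case the minimum equals $\dist(u,v)$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that strongly sublinear separators alone give universal graphs whose size is optimal up to a polylogarithmic factor. We have not determined this factor. The exponent $c$ in our proofs is large and depends on the class. Does every class with strongly sublinear separators have induced-universal graphs with $O(n)$ vertices, and subgraph-universal graphs with $O(n\log n)$ edges? Contact graphs of balls in $\mathbb R^3$ would be a natural test case.

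Theorem~\ref{thm:threshold} locates the threshold for size $n^{1+o(1)}$ in terms of expansion, but not in terms of separators. The class in part~(b) contains subdivided expanders, which only have separators of linear size. We do not know whether bounded degeneracy, together with separators of size $o(m)$ in all $m$-vertex subgraphs, already suffices for hosts of size $n^{1+o(1)}$.

\end{document}
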